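\documentclass[a4paper,UKenglish,thm-restate]{lipics-v2021}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\title{Subset Sum in Linear Time}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation~Design and analysis of algorithms}
\keywords{Subset Sum, pseudo-polynomial algorithms, sparse convolution}
\nolinenumbers
\hideLIPIcs

\newcommand\bigO{\mathcal{O}}
\newcommand\Sums{\mathcal{S}}
\newcommand\FF{\mathbb{F}}
\newcommand\Product{\textnormal{\textsc{Product}}}
\newcommand\Sumset{\textnormal{\textsc{Sumset}}}
\newcommand\SubsetSums{\textnormal{\textsc{SubsetSums}}}

\begin{document}

\maketitle

\begin{abstract}
    In the \emph{Subset Sum} problem we are given $n$ positive integers and a target $t$, and we look for a subset that sums to $t$.
    Near-linear algorithms have been known since the work of Bringmann (SODA'17), and Jin and Wu (SOSA'19) brought the running time down to $\bigO(n + t\log^2 t)$.
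    For the modular variant, a series of papers has removed all logarithmic factors.
    Their techniques do not carry over to the original problem, which contains Boolean convolution as a special case.

    We show that Subset Sum can be solved in $\bigO(n+t)$ time on a word RAM.
    The algorithm is randomized, has one-sided error, and returns a solution.
    In the same time it can answer all targets up to $t$, each with constant probability of success.

    We split the input along a random binary tree and make the cost of its levels decrease geometrically.
    A level with many dense sumsets reduces to an instance of Modular Subset Sum.
    On the other levels we use a new procedure for multiplying polynomials over $\FF_2$, which gains a power of the density of the product and loses no logarithmic factor.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

An instance of \emph{Subset Sum} consists of a multiset $X$ of $n$ positive integers and a target $t$.
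The task is to find a subset of $X$ whose elements add up to $t$.
The $\bigO(nt)$ algorithm of Bellman \cite{Bellman1957} is a standard example of dynamic programming.
Pisinger \cite{Pisinger2003} improved it by a logarithmic factor using word parallelism, and Koiliaris and Xu \cite{Koiliaris2019} obtained the first polynomial improvement.
Bringmann \cite{Bringmann2017} then gave a randomized $\widetilde{\bigO}(n+t)$ algorithm,\footnote{The notation $\widetilde{\bigO}$ hides polylogarithmic factors.}
which was recently derandomized by Chan \cite{Chan2026}.
To our knowledge, the best explicit bound is $\bigO(n+t\log^2 t)$, due to Jin and Wu \cite{Jin2019}.
The core of their algorithm is a power series exponential, which alone uses $\Theta(t\log t)$ word operations.
Under SETH there is no $t^{1-\varepsilon}2^{o(n)}$ algorithm \cite{Abboud2022}, so the remaining question is how close to linear one can get.

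This question has been answered for \emph{Modular Subset Sum}, where the sums are taken modulo $m$.
The first near-linear algorithm, by Axiotis et al.\ \cite{Axiotis2019}, was simplified and accelerated in \cite{Axiotis2021,Cardinal2021}.
Pot\k{e}pa \cite{Potepa2021} achieved deterministic time $\bigO(m\log m\cdot\alpha(m))$ with the shift-tree data structure, and Le and Le \cite{Le2026} recently reached $\bigO(m)$.
These algorithms charge the work of each Bellman's iteration to the residues that it discovers.
For shift-trees and their predecessors, this works because a cyclic shift of a set gains exactly as many elements as it loses.
The balance breaks down when sums above $t$ are discarded, and all known near-linear algorithms for the original problem rely on fast convolution instead.

Another line of work takes the largest element $w$ as the parameter.
Chen, Lian, Mao and Zhang \cite{Chen2024} obtained time $\widetilde{\bigO}(n+\sqrt{wt})$.
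Very recently, Jin and Mao \cite{JinMao2026}, and independently Chen, Mao and Zhang \cite{Chen2026}, achieved $\bigO(n+w^{1+o(1)})$.
These bounds are sublinear in $t$ when all elements are much smaller than the target, but they are superlinear when $w$ is close to $t$.

\subsection{Our contributions}

We remove all logarithmic factors from the running time of Subset Sum.

\begin{theorem}[name=,restate=MainSearch]
    \label{thm:search}
    There is a randomized algorithm that runs in $\bigO(n+t)$ time and either returns a subset of $X$ with sum $t$ or reports failure.
    If such a subset exists, the algorithm finds one with probability at least $0.9$.
\end{theorem}

\begin{theorem}[name=,restate=MainAll]
    \label{thm:all}
    There is a randomized algorithm that runs in $\bigO(n+t)$ time and returns a set $S\subseteq\{0,\dots,t\}$ with the following properties.
    Each subset sum of $X$ not exceeding $t$ belongs to $S$ with probability at least $0.9$.
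    With probability $1-\bigO(t^{-10})$, every element of $S$ is a subset sum of $X$.
\end{theorem}

Both theorems also hold if $X$ is given as $n$ distinct elements with multiplicities, so they cover the bounded and unbounded variants of the problem.
Repeating the second algorithm $\bigO(\log t)$ times yields exactly the set of subset sums up to $t$, with high probability, in $\bigO(n+t\log t)$ time.

The input may consist of $\Theta(t)$ distinct elements, so the bound is optimal as a function of $n+t$.
Moreover, the $\bigO(t)$ term in Theorem \ref{thm:all} cannot be lowered without a sublinear algorithm for Boolean convolution.
Indeed, let $A,B\subseteq\{0,\dots,u\}$ and take the elements $8u+a$ for $a\in A$ and $12u+b$ for $b\in B$.
The subset sums between $20u$ and $22u$ are exactly the numbers $20u+a+b$.
For this special case, a linear-time algorithm with constant error per output is due to Indyk \cite{Indyk1998}.

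We note what our results do not give.
They use randomness in an essential way, and we do not know a deterministic linear-time algorithm.
They also leave open whether time $\widetilde{\bigO}(n+w)$ is possible.
We make no attempt to optimize the constants.

\paragraph*{Sketch of the algorithm}

We start from the random partitioning and color coding of Bringmann \cite{Bringmann2017}, arranged in a single binary tree.
An element of size about $t/2^\ell$ is placed in a random node on level $\ell$.
A node on that level then receives about a $2^{-\ell}$ fraction of the solution, so it only has to keep sums up to roughly $t/2^\ell$.
There are $2^\ell$ such nodes.
Even with linear-time convolution, each of the $\Theta(\log t)$ levels costs $\Omega(t)$.

We reduce the cost of level $\ell$ to $t/2^{\Omega(\ell)}$ using the dense-or-sparse dichotomy of Chen, Lian, Mao and Zhang \cite{Chen2024}.
If $2^{\ell/2}$ nodes have sets of density above $2^{-\ell/8}$, then these sets add up to a long arithmetic progression with a small difference $d$.
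As in the algorithms for dense instances \cite{Galil1991,Bringmann2021dense}, the subset sums of all elements up to $t/2^\ell$ are then determined by their residues modulo $d$, except near the two ends of their range.
The ends are handled by recursion with target $t/8$, and the tree is restarted with the larger elements only.
Otherwise, almost all sets on the level are sparse, and we want to add them proportionally faster.

\paragraph*{Sketch of the multiplication procedure}

Known sparse convolution algorithms spend $\Omega(\log t)$ time per output element \cite{Bringmann2021sparse,JinXu2024}.
This is good enough on deep levels.
On the top $\Theta(\log\log t)$ levels the density is too high to pay for the logarithm, and these levels are the main obstacle.

Following Indyk \cite{Indyk1998}, we replace a sumset by a product of two random polynomials over $\FF_2$.
We show that a product of degree $\bigO(N)$ and density $\delta$ can be computed exactly in time $\bigO(\delta^{1/8}N)+o(N)$.
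The procedure keeps an estimate of the product, and reduces its error modulo two random binomials $x^m-1$.
It flips each coefficient that both remainders mark as wrong.
Correcting an estimate by repeated hashing is a familiar idea in sparse multiplication \cite{Nakos2020,Giorgi2020}.
The difference is that we never recover the index of a term, which would take $\log N$ bits.
All positions are instead decoded at once by bitwise operations.

\subsection{Preliminaries}

We work on a word RAM with logarithmic word length and access to random words.
Logarithms are binary.
We write $[a;b]$ for the set of integers between $a$ and $b$, and $A+B$ for the sumset $\{a+b : a\in A, b\in B\}$.
For a multiset $Y$, we denote its sum by $\sigma(Y)$ and the set of its subset sums by $\Sums(Y)$.
Copies of the same integer are treated as distinct elements.

Our algorithm is recursive.
From now on $t_0$ is the target given in the input, and $t$ is the target of the current call.
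We assume that $t_0$ exceeds a suitable constant, as otherwise Bellman's algorithm suffices.

Polynomials over $\FF_2$ are stored \emph{packed}, with $\Theta(\log t_0)$ coefficients per word.
By $P[i]$ we denote the coefficient of $x^i$ in $P$, and by $|P|$ the number of nonzero coefficients.
We use three known results.

\begin{lemma}[\cite{Indyk1998}; see \cite{Chan2023} for a full proof]
    \label{lem:dense-product}
    Two polynomials over $\FF_2$ of degree at most $N$ can be multiplied in $\bigO(N)$ time.
\end{lemma}

\begin{lemma}[\cite{Bringmann2022}]
    \label{lem:sparse-sumset}
    There is a constant $c_0\geq 1$ such that, for nonempty $A,B\subseteq[0;N]$, the set $A+B$ can be computed deterministically in $\bigO(|A+B|\log^{c_0}N)$ time.
\end{lemma}

\begin{lemma}[\cite{Lev2010}]
    \label{lem:lev}
    Let $k,l\geq1$ and $q\geq3$ be integers with $k\geq2\lceil(l-1)/(q-2)\rceil$.
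    Suppose that each of the sets $A_1,\dots,A_k\subseteq[0;l]$ has at least $q$ elements and is not contained in an arithmetic progression with difference greater than $1$.
    Then $A_1+\dots+A_k$ contains $k(q-1)$ consecutive integers.
\end{lemma}

We also apply a standard reduction of multiplicities, see e.g.\ \cite{Koiliaris2019}.
A multiset is \emph{reduced} if it contains each integer at most twice.

\begin{lemma}
    \label{lem:reduce}
    In $\bigO(n+t_0)$ time we can compute a reduced multiset $X'$ of integers from $[1;t_0]$ with $\Sums(X')\cap[0;t_0]=\Sums(X)\cap[0;t_0]$.
    In the same time, a subset of $X'$ can be converted to a subset of $X$ with the same sum.
\end{lemma}
\begin{proof}
    We store the multiplicities in an array and process $a=1,\dots,t_0$ in order.
    If $a$ has $c\geq3$ copies, we merge $\lfloor(c-1)/2\rfloor$ pairs of them into copies of $2a$.
    At least one copy of $a$ remains, so all of $0,a,\dots,ca$ can still be formed, and the subset sums do not change.
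    Elements greater than $t_0$ are dropped.
    To convert a subset, we undo the merges in reverse order.
\end{proof}

\section{Sparse products}
\label{sec:product}

\subsection{Overview}

In this section we prove the following lemma.

\begin{lemma}
    \label{lem:product}
    Fix a constant $c>0$ and let $N$ be sufficiently large.
    Given $P,Q\in\FF_2[x]$ of degree at most $N$ and $\delta\in(0,1]$, the procedure $\Product(P,Q,\delta)$ returns $PQ$ with probability at least $1-N^{-c}$.
    Its expected running time is $\bigO(N)$.
    If $|PQ|\leq\delta N$, the expected running time is
    \[
        \bigO\left(\delta^{1/8}N+\frac{N\log\log N}{\log N}\right).
    \]
\end{lemma}

If $\delta>1/2$, we simply use Lemma \ref{lem:dense-product}, so assume that $\delta\leq1/2$.
Let $U=2N+1$ be the number of coefficients of the product.
The procedure maintains an estimate $W$ and a number $\eta$, which is meant to bound the density of the error $E=PQ+W$.
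The error is never computed in full.
At the end we test whether it is zero, and fall back on dense multiplication if it is not.

\begin{algorithm}[H]
    \caption{The $\Product$ procedure}
    \begin{algorithmic}[1]
        \Function{Product}{$P,Q,\delta$}
            \State $W\gets0$, \ $\eta\gets\delta$
            \While{$\eta U\geq1$}
                \State $M\gets\lceil\eta^{1/8}U\rceil$
                \State draw $m_1,m_2$ independently and uniformly from $[M;2M-1]$
                \State $E_j\gets(PQ+W)\bmod(x^{m_j}-1)$ for $j=1,2$
                \State $W\gets W+\sum_{i=0}^{U-1}E_1[i\bmod m_1]\cdot E_2[i\bmod m_2]\cdot x^i$ \label{line:flip}
                \State $\eta\gets\eta^{5/4}$
            \EndWhile
            \If{$W$ passes the test from Section \ref{sec:test}}
                \State \Return $W$
            \EndIf
            \State \Return $PQ$ computed by Lemma \ref{lem:dense-product}
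        \EndFunction
    \end{algorithmic}
\end{algorithm}

\subsection{Reducing the error}

\begin{lemma}
    \label{lem:round}
    If $|E|\leq\eta U$ before an iteration of the loop, then $|E|\leq\eta^{5/4}U$ after it with probability at least $1-3\eta^{1/4}$.
\end{lemma}
\begin{proof}
    We say that a modulus $m$ \emph{disturbs} a position $i\in[0;U-1]$ if there is $y\neq i$ with $E[y]=1$ and $y\equiv i\pmod m$.
    If $m_j$ does not disturb $i$, then $E_j[i\bmod m_j]=E[i]$.

    For a fixed $y\neq i$, the number $|y-i|<U$ has at most $U/M$ divisors that are at least $M$, because their cofactors are distinct and at most $U/M$.
    Hence a random modulus disturbs $i$ with probability at most
    \[
        \eta U\cdot\frac{U}{M}\cdot\frac1M\leq\eta^{3/4}.
    \]
    A wrong coefficient is corrected in line \ref{line:flip} unless at least one of the two moduli disturbs it.
    A correct coefficient is flipped only if both moduli disturb it.
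    The expected number of wrong coefficients after the iteration is therefore at most
    \[
        \eta U\cdot2\eta^{3/4}+U\cdot\eta^{3/2}\leq3\eta^{3/2}U.
    \]
    The lemma follows from Markov's inequality.
\end{proof}

Since $\delta\leq1/2$, the value of $\eta$ shrinks by a factor of at least $2^{1/4}$ in each iteration.
If $|PQ|\leq\delta N$, the bound $|E|\leq\eta U$ holds initially, and by the union bound it is preserved throughout with probability $1-\bigO(\delta^{1/4})$.
The loop ends with $\eta U<1$, so in this case $W=PQ$.

\subsection{Testing the result}
\label{sec:test}

We draw a random prime $m$ between $U^{3/4}$ and $2U^{3/4}$, and check that $x^m-1$ divides $E$.
Suppose that $E\neq0$.
For distinct odd primes $m$, the polynomials $(x^m-1)/(x-1)$ are pairwise coprime over $\FF_2$.
As $\deg E<U$, only $\bigO(U^{1/4})$ of them can divide $E$.
There are $\Omega(U^{3/4}/\log U)$ primes to choose from, so the check succeeds with probability at most $U^{-1/3}$.
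The test consists of $\lceil3c\rceil$ independent checks, and thus accepts a wrong $W$ with probability at most $N^{-c}$.

\subsection{Running time}

Every modulus $m$ used above satisfies $U^{3/4}\leq m=\bigO(U)$.
A packed polynomial with $U$ coefficients is reduced modulo $x^m-1$ by cutting it into pieces of length $m$ and adding them up, which takes $\bigO(N/\log N)$ time.
To compute $E\bmod(x^m-1)$, we reduce $P$, $Q$ and $W$, multiply the first two remainders by Lemma \ref{lem:dense-product}, reduce again and add the third.
This takes $\bigO(m+N/\log N)$ time.
In line \ref{line:flip}, we repeat $E_1$ and $E_2$ periodically up to length $U$ and take their bitwise conjunction, again in $\bigO(N/\log N)$ time.

There are $\bigO(\log\log N)$ iterations, and the values of $M$ sum to $\bigO(\delta^{1/8}N+\log\log N)$.
The test, including a sieve for the primes, takes $\bigO(N/\log N)$ time.
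The fallback takes $\bigO(N)$ time, and if $|PQ|\leq\delta N$ it is needed with probability $\bigO(\delta^{1/4})$.
This completes the proof of Lemma \ref{lem:product}.

\begin{remark}
    \label{rem:ideal}
    In the rest of the paper we analyse the \emph{ideal execution}, in which the test has the same cost but never accepts a wrong estimate.
    In this execution $\Product$ is always correct, and the time bounds above still hold.
    We return to the real execution in Section \ref{sec:conclusion}.
\end{remark}

\section{Computing sumsets}
\label{sec:sumset}

Fix a target $t>t_0^{1/4}$ and let $L=\lceil\frac23\log t\rceil$.
For each level $\ell\in[0;L]$ we define
\[
    w_\ell=t/2^\ell,\qquad N_\ell=\lfloor(2\ell+8)w_\ell\rfloor,\qquad \delta_\ell=2^{-\ell/8},\qquad k_\ell=4\ell+16.
\]
The sequence $N_\ell$ is non-increasing.
For $\ell<L$ we have $t^{1/3}\leq w_\ell\leq N_\ell\leq8t$ and $\delta_\ell N_\ell\geq t^{1/4}$.

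We now provide a procedure $\Sumset_\ell(A,B)$ for $\ell<L$.
It takes lists of two sets $A,B\subseteq[0;N_\ell]$, both containing $0$, and returns a list of a set $C$.
A set is \emph{large} on level $\ell$ if it has more than $\delta_\ell N_\ell$ elements.
A call is \emph{heavy} if at least one of $A$, $B$, $C$ is large.

\begin{lemma}
    \label{lem:sumset}
    There is a constant $\gamma>0$ such that $\Sumset_\ell$ can be implemented with the following guarantees:
    \begin{alphaenumerate}
        \item $0\in C\subseteq A+B$;
        \item each element of $A+B$ belongs to $C$ with probability at least $1-1/(16k_\ell^2)$;
        \item an adaptive sequence of at most $q$ calls, of which at most $q'$ are heavy, takes expected time
        $\bigO\big((\ell+1)N_\ell\cdot(2^{-\gamma\ell}q+2^{\ell/16}q')\big)$.
    \end{alphaenumerate}
\end{lemma}
\begin{proof}
    Let $c_1=16c_0$ and $\gamma=\min\{1/64,1/(2c_1)\}$.
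    We drop the subscript $\ell$ from $N_\ell$, $\delta_\ell$ and $k_\ell$.

    If $\ell>c_1\log\log t$, we compute $C=A+B$ by Lemma \ref{lem:sparse-sumset}.
    Here $\log^{c_0}t\leq2^{\ell/16}$, so a call takes $\bigO(2^{\ell/16}|C|)$ time.
    This is $\bigO(2^{\ell/16}N)$ for every call, and $\bigO(2^{-\ell/16}N)$ if the call is not heavy.

    If $\ell\leq c_1\log\log t$, we perform $r=\lceil\log_{4/3}(16k^2)\rceil=\bigO(\ell+1)$ trials.
    In each trial we draw independent uniform bits $\alpha_a$ and $\beta_b$, and call $\Product(P,Q,\delta)$ for
    \[
        P=\sum_{a\in A}\alpha_ax^a,\qquad Q=\sum_{b\in B}\beta_bx^b.
    \]
    The set $C$ consists of $0$ and all exponents that appear in any of the products.
    Property (a) is clear.
    Let $s=a+b$ with $a\in A$ and $b\in B$.
    With probability $1/2$ we have $\beta_b=1$, and then flipping $\alpha_a$ flips the coefficient of $x^s$ in $PQ$.
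    So a trial finds $s$ with probability at least $1/4$, which gives (b).

    It remains to prove (c) in this case.
    We convert $A$ and $B$ to packed form once, mask them with random words in each trial, and convert the bitwise disjunction of the products to a list at the end.
    Apart from the calls to $\Product$, this takes $\bigO(|A|+|B|+|C|+rN/\log N)$ time.
    By the bound on $\ell$ we have
    \[
        \frac{\log\log N}{\log N}=\bigO\left(\frac1{\sqrt{\log t}}\right)=\bigO(2^{-\gamma\ell}).
    \]
    Whether $|PQ|\leq\delta N$ is determined before $\Product$ draws its random bits.
    If it holds, $\Product$ takes expected time $\bigO(2^{-\gamma\ell}N)$ by Lemma \ref{lem:product}.
    If it does not, $\Product$ takes expected time $\bigO(N)$ and the call to $\Sumset_\ell$ is heavy.
    The second case thus occurs at most $rq'$ times, and the bound follows.
\end{proof}

\section{Dense levels}
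\label{sec:dense}

In this section we show that if many disjoint parts of a multiset generate large sets, then most of its subset sums are described by a small modular instance.

\begin{lemma}
    \label{lem:dense}
    Let $30\leq\ell<L$, and let $X'$ be a reduced multiset of integers from $[1;w_\ell]$.
    Suppose that we are given $g=\lceil2^{\ell/2}\rceil$ pairwise disjoint parts $G_1,\dots,G_g$ of $X'$, and sets $D_1,\dots,D_g$ that are large on level $\ell$ and satisfy
    \[
        0\in D_i\subseteq\Sums(G_i)\cap[0;2N_\ell].
    \]
    Let $d$ be a most frequent value among $\gcd(D_1),\dots,\gcd(D_g)$.
    Then $d<4/\delta_\ell$, and for every integer $s$ with $t/8\leq s\leq\sigma(X')/2$ the following holds:
    \begin{alphaenumerate}
        \item $s\in\Sums(X')$ if and only if some subset sum of $X'$ is congruent to $s$ modulo $d$;
        \item if $s\in\Sums(X')$, then in $\bigO(t)$ time we can find $Q\subseteq X'$ such that $s-\sigma(Q)$ is at most $t/8$ and belongs to $\Sums(X'\setminus Q)$.
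    \end{alphaenumerate}
\end{lemma}
\begin{proof}
    We drop the subscript $\ell$ and write $\Sigma=\sigma(X')$.
    Recall that $\delta N\geq t^{1/4}\geq4$.
    A set of multiples of $d'$ within $[0;2N]$ has at most $2N/d'+1$ elements, so each $\gcd(D_i)$ is less than $4/\delta$.
    Hence at least $2^{\ell/2}\delta/4$ of the sets have greatest common divisor $d$.
    Since $\ell\geq30$, this number is at least $44/\delta$, and also
    \begin{equation}
        \label{eq:small}
        \frac{20N}{\delta}+dw\leq(40\ell+164)\cdot2^{-7\ell/8}\cdot t\leq\frac{t}{16}.
    \end{equation}

    One direction of (a) is trivial.
    For the other, let $R\subseteq X'$ satisfy $\sigma(R)\equiv s\pmod d$.
    Among any $d$ integers there is a nonempty subset with sum divisible by $d$, so we may assume that $|R|<d$.

    \subparagraph*{Finding a progression.}
    Let $q=\lceil\delta N\rceil$ and $k=2\lceil2N/(q-2)\rceil$.
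    As $q-2\geq\delta N/2$, we have $k\leq10/\delta$.
    There are at least $40/\delta\geq4k$ parts $G_i$ that are disjoint from $R$ and have $\gcd(D_i)=d$.
    We choose the $k$ of them with the smallest sums, and denote their union by $G$.
    Then $\sigma(G)\leq\Sigma/4$.

    We apply Lemma \ref{lem:lev} with $l=2N$ to the corresponding sets $D_i/d$.
    Their sumset contains $k(q-1)\geq4N$ consecutive integers.
    It follows that $\Sums(G)$ contains all multiples of $d$ in an interval $[a;b]$, where
    \[
        a\geq0,\qquad b-a\geq dw,\qquad b\leq2kN\leq20N/\delta.
    \]

    \subparagraph*{Reaching the progression.}
    From $X'\setminus(G\cup R)$ we repeatedly remove a nonempty set of at most $d$ elements with sum divisible by $d$, until fewer than $d$ elements are left.
    Let $Q_1,\dots,Q_p$ be the removed sets, and let
    \[
        r_j=s-\sigma(R)-\sigma(Q_1\cup\dots\cup Q_j)\qquad\text{for }j\in[0;p].
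    \]
    These numbers are multiples of $d$, and they decrease in steps of at most $dw$.
    By \eqref{eq:small}, the first one satisfies $r_0\geq t/8-dw>b$.
    Since $\Sigma\geq2s\geq t/4$, the last one satisfies
    \[
        r_p\leq s-(\Sigma-\sigma(G)-dw)\leq dw-\Sigma/4\leq0.
    \]
    So there is $j$ with $r_j\in[a;b]$, and then $r_j\in\Sums(G)$.
    A subset of $G$ with sum $r_j$, together with $R,Q_1,\dots,Q_j$, has sum $s$.
    This proves (a).

    For (b), let $j'$ be the first index with $s-\sigma(Q_1\cup\dots\cup Q_{j'})\leq t/8$, and take $Q=Q_1\cup\dots\cup Q_{j'}$.
    By \eqref{eq:small} we have $r_j+\sigma(R)\leq t/16$, so $j'\leq j$.
    Thus $Q$ is contained in the solution constructed above.
    Note that $Q$ can be found without knowing $a$ and $b$.
    We obtain $R$ from Bellman's algorithm modulo $d$, by following back-pointers from the first discovery of each residue; this uses fewer than $d$ elements.
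    We obtain each $Q_i$ in $\bigO(d)$ time by comparing prefix sums modulo $d$.
    As $|X'|\leq2w$, both steps take $\bigO(wd)=\bigO(t)$ time.
    Computing the greatest common divisors and choosing $G$ takes $\bigO(w+g(N+\log t))=\bigO(t)$ time.
\end{proof}

\section{Subset Sum}
\label{sec:subset-sum}

\subsection{The algorithm}

We describe a procedure $\SubsetSums(X,t)$, where $X$ is a reduced multiset of integers from $[1;t]$.
It returns a subset of $\Sums(X)\cap[0;t]$ that contains $0$.
If $t\leq t_0^{1/4}$, it runs Bellman's algorithm in $\bigO(t^2)$ time.
Otherwise, we use the parameters from Section \ref{sec:sumset}.

Let $X_{\geq\ell}$ be the multiset of elements of $X$ that are at most $w_\ell$.
Note that $|X_{\geq\ell}|\leq2w_\ell$.
We build a perfect binary tree with levels $0,\dots,L$.
For each $\ell<L$, every element of $X_{\geq\ell}\setminus X_{\geq\ell+1}$ is \emph{stored} in an independent, uniformly random node on level $\ell$.
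We denote by $X_v$ the multiset of elements stored in the subtree of a node $v$.

The algorithm processes the levels bottom-up and computes a set $Z_v$ for each node.
It also maintains a level $h$, initially equal to $L$.
The elements of $X_{\geq h}$ are \emph{set aside}: they do not contribute to the sets $Z_v$, and are dealt with at the end.

A node is \emph{dense} if a call to $\Sumset_\ell$ made while processing it is heavy.
In that case we keep a large input or output of this call as the \emph{certificate} of the node.
As soon as a level $\ell\geq30$ has $\lceil2^{\ell/2}\rceil$ dense nodes, we abandon it and set $h$ to $\ell$.

\begin{algorithm}[H]
    \caption{The $\SubsetSums$ procedure for $t>t_0^{1/4}$}
    \begin{algorithmic}[1]
        \Function{SubsetSums}{$X,t$}
            \State store the elements of $X\setminus X_{\geq L}$ in random nodes
            \State $h\gets L$, \ $Z_v\gets\{0\}$ for all nodes $v$
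            \For{$\ell\gets L-1,\dots,0$}
                \For{each node $v$ on level $\ell$, with children $v'$ and $v''$}
                    \For{$3\ell+10$ repetitions}
                        \State color the elements stored in $v$ randomly with $k_\ell^2$ colors
                        \State $C\gets\Sumset_\ell(Z_{v'},Z_{v''})\cap[0;N_\ell]$
                        \For{each color, with set of values $B$}
                            \State $C\gets\Sumset_\ell(C,B\cup\{0\})\cap[0;N_\ell]$
                        \EndFor
                        \State $Z_v\gets Z_v\cup C$
                    \EndFor
                    \If{$\ell\geq30$ and level $\ell$ has $\lceil2^{\ell/2}\rceil$ dense nodes}
                        \State $h\gets\ell$, \ $Z_u\gets\{0\}$ for all nodes $u$ on level $\ell$
                        \State \textbf{break} \Comment{Continue with level $\ell-1$}
                    \EndIf
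                \EndFor
            \EndFor
            \State compute a set $S'$ of subset sums of $X_{\geq h}$ as described below
            \State \Return $\Sumset_0(Z_{\mathrm{root}}\cap[0;t],S')\cap[0;t]$ \label{line:final}
        \EndFunction
    \end{algorithmic}
\end{algorithm}

\subparagraph*{Elements set aside.}
If $h=L$, we compute $S'=\Sums(X_{\geq L})\cap[0;t]$ by Bellman's algorithm.

Otherwise, we use the certificates of the dense nodes on level $h$ to find the number $d$ from Lemma \ref{lem:dense}.
We solve Modular Subset Sum for $X_{\geq h}$ modulo $d$.
We also make two independent calls $\SubsetSums(X_{\geq h},\lfloor t/8\rfloor)$, and let $T$ be the union of their results.
For each $s\in[0;t]$ with $s\leq\sigma(X_{\geq h})$, we put
\[
    \bar s=\min\{s,\ \sigma(X_{\geq h})-s\}.
\]
If $\bar s<t/8$, we add $s$ to $S'$ when $\bar s\in T$.
If $\bar s\geq t/8$, we add $s$ to $S'$ when $\bar s$ is attainable modulo $d$.

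\subsection{Correctness}

\begin{lemma}
    \label{lem:correct}
    The output of $\SubsetSums(X,t)$ is contained in $\Sums(X)\cap[0;t]$.
    Each element of $\Sums(X)\cap[0;t]$ belongs to the output with probability at least $0.95$.
\end{lemma}
\begin{proof}
    We use induction on $t$.
    The base case is exact.

    When a level is finished or abandoned, each of its nodes satisfies $Z_v\subseteq\Sums(X_v\setminus X_{\geq h})$ for the current $h$.
    Indeed, on an abandoned level we have $Z_v=\{0\}$.
    On any other level, each repetition adds up sets that come from disjoint groups of elements of $X_v\setminus X_{\geq h}$.
    For the same reason, the certificate of a dense node $v$ contains $0$ and is a subset of $\Sums(X_v)\cap[0;2N_\ell]$.
    So if $h<L$, Lemma \ref{lem:dense} applies to $X'=X_{\geq h}$, with the parts $X_v$ of the dense nodes.
    By taking complements, $s\in\Sums(X_{\geq h})$ if and only if $\bar s\in\Sums(X_{\geq h})$.
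    Hence $S'\subseteq\Sums(X_{\geq h})$, and the first claim follows.

    Now fix $Y\subseteq X$ with $\sigma(Y)\leq t$.
    We bound the probabilities of four bad events.

    \subparagraph*{Some node is overloaded.}
    A node $v$ on level $\ell<L$ is \emph{overloaded} if $\sigma(Y\cap X_v)>N_\ell$.
    This sum consists of independent terms, each at most $w_\ell$, and its expectation is at most $t/2^\ell=w_\ell$.
    Using $e^z\leq1+2z$ for $z\in[0,1]$, we get
    \[
        \mathbb{E}\left[e^{\sigma(Y\cap X_v)/w_\ell}\right]\leq e^2.
    \]
    By Markov's inequality, $v$ is overloaded with probability at most $e^{-2\ell-6}$.
    The sum over all nodes is less than $0.005$.
    From now on, we fix a placement of the elements in which no node is overloaded.

    \subparagraph*{Some node misses its part of $Y$.}
    We want each node to satisfy $\sigma((Y\cap X_v)\setminus X_{\geq h})\in Z_v$ at the end of its level, for the current $h$.
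    This holds trivially on level $L$ and on abandoned levels.
    Consider the processing of a node $v$ on level $\ell$ whose children have this property.

    The elements stored in $v$ exceed $w_\ell/2$, so at most $k_\ell$ of them belong to $Y$.
    They receive distinct colors with probability at least $1/2$.
    In that case the repetition can build the required sum through $k_\ell^2+1$ partial sums, none of which exceeds $N_\ell$.
    By Lemma \ref{lem:sumset}(b), the calls lose one of them with probability at most $1/8$.
    So each repetition succeeds with probability at least $3/8$, whatever happened before.
    All repetitions fail with probability at most $(5/8)^{3\ell+10}\leq4^{-\ell}/100$.
    The sum over all nodes is at most $0.02$.

    \subparagraph*{The set $S'$ misses its part of $Y$.}
    Let $s=\sigma(Y\cap X_{\geq h})$ for the final $h$.
    If $h=L$ or $\bar s\geq t/8$, then $s\in S'$ with certainty.
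    Otherwise, $\bar s$ is determined before the two recursive calls, and both of them miss it with probability at most $0.05^2$.

    \subparagraph*{The last call misses $\sigma(Y)$.}
    The call in line \ref{line:final} loses the sum of the two parts with probability less than $0.001$.

    The four bounds add up to less than $0.05$.
\end{proof}

\subsection{Running time}

\begin{lemma}
    \label{lem:time}
    For $t\leq t_0$, the expected running time of $\SubsetSums(X,t)$ is $\bigO(t+t_0^{3/4})$.
\end{lemma}
\begin{proof}
    Consider a level $\ell$.
    Each of its $2^\ell$ nodes makes $\bigO((\ell+1)^3)$ calls to $\Sumset_\ell$.
    Heavy calls occur only in dense nodes, and we process $\bigO(2^{\ell/2})$ of those; for $\ell<30$ this is trivial.
    As $N_\ell=\bigO((\ell+1)t/2^\ell)$, Lemma \ref{lem:sumset}(c) bounds the expected time of all these calls by
    \[
        \bigO\left((\ell+1)^5\cdot\left(2^{-\gamma\ell}+2^{-7\ell/16}\right)\cdot t\right).
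    \]
    Unions and truncations take time linear in the sizes of the sets, using one auxiliary array of length $\bigO(t)$, so we charge them to the calls.
    The colorings take $\bigO((\ell+1)w_\ell+(\ell+1)^32^\ell)$ time.
    Since $2^L=\bigO(t^{2/3})$, the total over all levels is $\bigO(t)$.

    We turn to the set $S'$.
    If $h=L$, there are at most $2t^{1/3}$ elements with total sum at most $2t^{2/3}$, so Bellman's algorithm takes $\bigO(t)$ time.
    If $h<L$, we find $d$ in $\bigO(t)$ time.
    The modular instance is small enough for Bellman's algorithm too, which takes $\bigO(w_hd)=\bigO(t)$ time.
    Filling $S'$ and executing line \ref{line:final} also take $\bigO(t)$ time.

    Each call thus takes expected time $\bigO(t)$ and makes at most two recursive calls with target at most $t/8$.
    This sums to $\bigO(t)$ outside of the base cases.
    The recursion tree has at most $2t_0^{1/4}$ leaves, and each base case takes $\bigO(t_0^{1/2})$ time.
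\end{proof}

\subsection{Recovering a solution}

\begin{lemma}
    \label{lem:recover}
    Let $X$ be reduced and let $t\in\Sums(X)\cap[0;t_0]$.
    A subset of $X$ with sum $t$ can be found in expected time $\bigO(t+t_0^{3/4}\log t_0)$.
\end{lemma}
\begin{proof}
    We drop the elements greater than $t$, and repeat $\SubsetSums(X,t)$ until its output contains $t$.
    By Lemmas \ref{lem:correct} and \ref{lem:time}, this takes expected time $\bigO(t+t_0^{3/4})$.
    We keep all sets computed in the last run and trace the sum back through them.

    Given an element of the output of $\Sumset_\ell(A,B)$, we split it into an element of $A$ and an element of $B$ in $\bigO(|A|+|B|)$ time, using an auxiliary array.
    Starting from line \ref{line:final} and descending the tree, we obtain a subset of $X\setminus X_{\geq h}$ and a residual sum $s\in S'$.
    Each stored set is visited $\bigO(1)$ times, so this costs no more than the run itself, up to a constant factor.

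    It remains to represent $s$ by elements of $X_{\geq h}$.
    If $h=L$, we follow the back-pointers of Bellman's algorithm, as we do in the base case.
    Otherwise, it is enough to represent $\bar s$ and take the complement if needed.
    If $\bar s<t/8$, we continue tracing in a recursive call that returned $\bar s$.
    If $\bar s\geq t/8$, Lemma \ref{lem:dense}(b) leaves us with a new instance, which has a solution and a target at most $t/8$.
    We solve it by the procedure of this lemma.

    Each instance gives rise to at most one new instance, with a target at least $8$ times smaller.
    There are $\bigO(\log t_0)$ instances in total, and the bound follows.
\end{proof}

\subsection{Putting it together}
\label{sec:conclusion}

We first reduce the input by Lemma \ref{lem:reduce}.
For Theorem \ref{thm:all} we then call $\SubsetSums(X,t_0)$, and for Theorem \ref{thm:search} we run the procedure from Lemma \ref{lem:recover}.
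In both cases we stop after $Kt_0$ steps, where $K$ is a constant.
If the time runs out, we return $\{0\}$ or report failure, respectively.
For $K$ large enough, Markov's inequality shows that the ideal execution is interrupted with probability at most $0.04$.
For Theorem \ref{thm:search}, this bound assumes that a solution exists.

The real execution agrees with the ideal one from Remark \ref{rem:ideal} until some test accepts a wrong product.
There are $\bigO(t_0)$ tests, and each of them has $N\geq t_0^{1/12}$.
With $c=132$ in Lemma \ref{lem:product}, the two executions differ with probability $\bigO(t_0^{-10})$.
Together with Lemma \ref{lem:correct}, this gives both guarantees of Theorem \ref{thm:all}.
For Theorem \ref{thm:search}, we convert the solution to a subset of the original input and verify it before returning, so a wrong subset is never reported.
We have proved our two results:

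\MainSearch*
\MainAll*

\end{document}
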